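\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\begin{center}
{\Large\bf Sharp heat kernel bounds on compact symmetric spaces\\[1mm] from $N$-fold products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the heat kernel of every compact symmetric space up to constant factors, uniformly in time and across the cut locus. Bounds of this precision were previously available in rank one. Ours follow from a two-point estimate for the heat kernel of the trigonometric Sutherland system of any affine Weyl group, with arbitrary non-negative multiplicities. We write this kernel as an $N$-fold product whose factors are so short that each of them is governed by a rational system. For the rational systems we prove the estimate conjectured by Graczyk and Sawyer, for all finite reflection groups. The main step there is a counting property of products of parabolic subgroups, obtained by fixing the gauge in a monodromy map.
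\end{abstract}

\section{Introduction}

The heat kernel of a Riemannian manifold, by which we mean the kernel $h_t$ of $e^{t\Delta/2}$, obeys Gaussian upper and lower bounds under mild assumptions \cite{St}. The constants in the two exponents differ, however, so the ratio of the bounds blows up as $t\to0$. We call a two-sided bound \emph{sharp} if this ratio stays bounded. Sharp bounds are known for few spaces. The main examples are the hyperbolic spaces \cite{DM} and, by the theorem of Anker, Ji and Ostellari \cite{AJ,AO}, all symmetric spaces of noncompact type.

On a compact manifold the cut locus creates a new difficulty, because the power of $t$ in the small time asymptotics jumps there \cite{Mol}. See \cite{CNO} for recent work on this phenomenon. Even the unit sphere $S^n$ was settled only in 2019, when Nowak, Sj\"ogren and Szarek \cite{NSS1} proved that, at geodesic distance $\theta$,
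\be
h_t\asymp t^{-n/2}\,e^{-\theta^2/2t}\,(t+\pi-\theta)^{-(n-1)/2},\qquad 0<t\le1 .
\label{sphere}
\ee
Here $f\asymp g$ means that $f/g$ lies between two positive constants. They later treated all compact symmetric spaces of rank one \cite{NSS2}, using a product formula for Jacobi polynomials. We know of no sharp bound for an irreducible compact symmetric space of higher rank. For compact groups the kernel is given by an explicit alternating sum, but its terms cancel near the cut locus.

In this paper we solve the problem in every rank. For a simply connected compact symmetric space of dimension $n$, with positive restricted roots $\Sigma_+$ and multiplicities $m_\alpha$, we prove that
\be
h_t(o,\Exp x)\asymp t^{-n/2}\,e^{-|x|^2/2t}\prod_{\alpha\in\Sigma_+}\bigl(t+\pi-\alpha(x)\bigr)^{-m_\alpha/2}
\label{main}
\ee
for $0<t\le1$ and all $x$ in the closed alcove.

The radial part of the Laplacian is conjugate to a trigonometric Sutherland Hamiltonian, up to an additive constant, and we actually estimate the heat kernel of any such system between any two points. Near a face of the alcove the system resembles a rational one, whose heat kernel is expressed by the Bessel function of Dunkl theory. Graczyk and Sawyer \cite{GS} conjectured a sharp bound for this function and proved it in type $A$. Anker and Trojan \cite{AT} treated the dihedral groups. For general root systems, Dziuba\'nski and Hejna \cite{DH} obtained two-sided bounds with different constants in the exponents. We need, and prove, the full conjecture.

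Our method has a formal resemblance to the work of Feh\'er and Pusztai \cite{FP} on spin Sutherland systems. They replace a compact group by its $N$-fold product, whose factors stand for consecutive intervals of lengths $1/\lambda_j$ with total length one. The gauge transformations $g_j\mapsto\eta_{j-1}g_j\eta_j^{-1}$ act on this product, and the monodromy $g_1\cdots g_N$ identifies the quotient with that of a single factor. A similar product structure appears twice below. With parabolic subgroups of a reflection group as factors, it describes the elements that contribute to the Bessel function at a given scale. With short time intervals as factors, it reduces the trigonometric system to rational ones, and the integral over the gauge parameters can then be estimated directly. Subdividing time is also the basis of Molchanov's asymptotics \cite{Mol}. What is new in our second step is uniformity at all the walls.

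The paper is arranged as follows. Section 2 contains three lemmas on finite reflection groups. In Section 3 we combine them with a known system of differential equations and arrive at Proposition \ref{P:rat}, the conjecture of \cite{GS}. Section 4 presents the main results: Theorem \ref{T:trig} on Sutherland systems and Theorem \ref{T:sym} on symmetric spaces. Section 5 points out some remaining questions, and a localization argument is deferred to the appendix.

\section{Parabolic subgroups and the monodromy map}

Let $W$ be a finite group generated by reflections of an $r$-dimensional Euclidean space $\fa$. We use the basic facts on such groups from \cite{Hum}. Let $R_+$ be a set of positive roots, normalized to unit length, and write $\alpha(x)=\langle\alpha,x\rangle$. Denote the reflections by $\sigma_\alpha$, the simple roots by $\alpha_i$ ($i\in S$), and the closed positive chamber by $C$. For $I\subseteq S$, let $W_I$ be generated by the simple reflections with indices in $I$. Then $W_I\cap W_J=W_{I\cap J}$, and the stabilizer $W_u$ of $u\in C$ is $W_I$ with $I=\{i:\alpha_i(u)=0\}$. We fix numbers $k_\alpha\ge0$ that depend only on the conjugacy class of $\sigma_\alpha$, and put
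\be
k(I):=\sum_{\alpha\in R_+:\ \sigma_\alpha\in W_I}k_\alpha,\qquad |k|:=k(S).
\ee

For $u,v\in C$ and $w\in W$ one has
\be
\langle u,v-wv\rangle\ge0,\quad\text{with equality if and only if } w\in W_uW_v .
\label{dom}
\ee
Indeed, let $z$ maximize $\langle u,\cdot\rangle$ on the orbit $Wv$. Then $\alpha_i(z)\ge0$ whenever $\alpha_i(u)>0$, since otherwise a reflection would increase the value. Acting by $W_u$, which permutes the maximizers, we can arrange that $\alpha_i(z)\ge0$ for the other $i$ as well, and then $z=v$. So the maximizers form the set $W_uv$. Since $\langle u,v-\sigma_\alpha v\rangle=2\alpha(u)\alpha(v)$, it follows from (\ref{dom}) that
\be
\sigma_\alpha\in W_IW_J\quad\Longrightarrow\quad \sigma_\alpha\in W_I\ \text{ or }\ \sigma_\alpha\in W_J .
\label{refl}
\ee

Now take $N\ge1$ and two chains of subsets,
\be
I_1\subseteq\dots\subseteq I_{N-1}\subseteq I_N=S,\qquad S=J_0\supseteq J_1\supseteq\dots\supseteq J_{N-1}.
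\ee
Put $K_a:=J_{a-1}\cap I_a$ and
\be
\Omega:=\bigcap_{a=1}^{N-1}W_{I_a}W_{J_a},
\label{Omega}
\ee
with $\Omega=W$ for $N=1$. We consider the monodromy map
\be
M\colon W_{K_1}\times\dots\times W_{K_N}\to W,\qquad M(w_1,\dots,w_N)=w_1\cdots w_N .
\ee
It is invariant under the gauge transformations $w_a\mapsto\eta_{a-1}w_a\eta_a^{-1}$, where $\eta_a\in W_{I_a\cap J_a}$ for $0<a<N$ and $\eta_0=\eta_N=e$. The following is an analogue of \cite[Lemma 1]{FP}.

\begin{lemma}\label{L:mon}
The image of $M$ is $\Omega$, and its fibres are the gauge orbits.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Write $I=I_{N-1}$ and $J=J_{N-1}=K_N$. The set $\Omega$ lies in $W_IW_J$. It is stable under right multiplication by $W_J$, because $J\subseteq J_a$ for all $a$. Therefore
\be
\Omega=\Omega'W_J,\qquad \Omega':=\Omega\cap W_I=\bigcap_{a=1}^{N-2}W_{I_a}W_{J_a\cap I}.
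\label{rec}
\ee
The last equality uses $W_{I_a}\subseteq W_I$, and an empty intersection means $W_I$. Thus $\Omega'$ is a set of the form (\ref{Omega}) in the group $W_I$, with factors $W_{K_1},\dots,W_{K_{N-1}}$. This proves the claim on the image.

If two $N$-tuples have the same monodromy, then $w_N'w_N^{-1}\in W_I\cap W_J$. The gauge transformation with this $\eta_{N-1}$ makes their last components equal, and the induction hypothesis applies to the others.
\end{proof}

The next lemma counts the neighbours of a point of $\Omega$ in the way one counts the dimension of a quotient: the factors contribute with a plus sign and the gauge groups with a minus sign.

\begin{lemma}\label{L:deg}
For every $w\in\Omega$,
\be
\deg_\Omega(w):=\sum_{\alpha\in R_+:\ w\sigma_\alpha\in\Omega}k_\alpha=\sum_{a=1}^Nk(K_a)-\sum_{a=1}^{N-1}k(I_a\cap J_a).
\ee
In particular, $\deg_\Omega$ is constant on $\Omega$.
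\end{lemma}

\begin{proof}
The case $N=1$ is clear. For $N>1$ we keep the notation of (\ref{rec}). For $v\in W_J$, the element $wv\sigma_\alpha$ lies in $\Omega$ exactly when $w\,(v\sigma_\alpha v^{-1})$ does. Hence $\deg_\Omega(wv)=\deg_\Omega(w)$, and we may assume that the last factor is trivial, that is, $w\in\Omega'$.

If $w\sigma_\alpha\in\Omega$, then $\sigma_\alpha\in W_IW_J$, so $\sigma_\alpha\in W_I\cup W_J$ by (\ref{refl}). For $\sigma_\alpha\in W_I$ the condition $w\sigma_\alpha\in\Omega$ means $w\sigma_\alpha\in\Omega'$. For $\sigma_\alpha\in W_J\setminus W_I$ it always holds. Consequently
\be
\deg_\Omega(w)=\deg_{\Omega'}(w)+k(J)-k(I\cap J),
\ee
where $\deg_{\Omega'}$ is computed in $W_I$. Induction finishes the proof.
\end{proof}

We shall apply this to the approximate sublevel sets of the function
\be
V(w):=\langle x,y-wy\rangle,\qquad x,y\in C\ \text{fixed}.
\ee
Let $\omega_i$ be the basis dual to the simple roots in their span, and set $x_i=\alpha_i(x)$, $y_j=\alpha_j(y)$. Then
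\be
V(w)=\sum_{i,j}x_iy_j\,c_{ij}(w),\qquad c_{ij}(w):=\langle\omega_i,\omega_j-w\omega_j\rangle\ge0 .
\ee
Define $\mu(w):=\max\{x_iy_j: c_{ij}(w)>0\}$, with $\max\emptyset=0$. There are constants $c_\pm>0$, depending only on $W$, such that
\be
c_-\mu(w)\le V(w)\le c_+\mu(w).
\label{Vmu}
\ee
For $s>0$ we introduce
\be
\Omega(s):=\{w\in W: s\mu(w)\le1\},\qquad \kappa(s):=\sum_{\alpha\in R_+:\ s\mu(\sigma_\alpha)>1}k_\alpha .
\ee

\begin{lemma}\label{L:out}
For every $s>0$ and every $w\in\Omega(s)$,
\be
\sum_{\alpha\in R_+:\ w\sigma_\alpha\notin\Omega(s)}k_\alpha=\kappa(s).
\ee
\end{lemma}

\begin{proof}
Label $S=\{1,\dots,N-1\}$ so that $x_1\le\dots\le x_{N-1}$. For $a\in S$ put
\be
I_a=\{1,\dots,a-1\},\qquad J_a=\{j: s\,x_ay_j\le1\}.
\ee
These form an increasing and a decreasing chain. Apply (\ref{dom}) to $u=\sum_{i\ge a}\omega_i$ and $v=\sum_{j\notin J_a}\omega_j$. It shows that $w\in W_{I_a}W_{J_a}$ if and only if $c_{ij}(w)=0$ for all $i\ge a$ and $j\notin J_a$. As $a$ varies, these pairs $(i,j)$ are precisely those with $s\,x_iy_j>1$. Hence $\Omega(s)$ is the set (\ref{Omega}). By Lemma \ref{L:deg} the sum in question does not depend on $w\in\Omega(s)$, and at $w=e$ it equals $\kappa(s)$.
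\end{proof}

\noindent{\bf Remark.} For Weyl groups, iterated products of parabolic subgroups occur in the study of smooth Schubert varieties \cite{RS}, and the link between smoothness and regularity of the Bruhat graph is due to Carrell and Peterson \cite{Car}. Lemma \ref{L:deg} is a weighted instance of this phenomenon.

\section{The rational systems}

We first recall some results of Dunkl theory, all of which can be found in \cite{Ros}. The Dunkl operators are
\be
T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\frac{f(x)-f(\sigma_\alpha x)}{\alpha(x)} .
\ee
The Dunkl kernel $E(x,y)$ is the real analytic solution of $T_\xi E(\cdot,y)=\langle\xi,y\rangle E(\cdot,y)$ with $E(0,y)=1$. It is positive and satisfies $E(wx,wy)=E(x,y)$. Put $\delta_0=\prod_{\alpha\in R_+}|\alpha(x)|^{2k_\alpha}$. The operator $\frac12\sum_iT_{e_i}^2$, with $e_i$ an orthonormal basis, is essentially self-adjoint on the Schwartz space in $L^2(\fa,\delta_0\,dx)$. Its heat kernel is a constant multiple of $t^{-r/2-|k|}e^{-(|x|^2+|y|^2)/2t}E(x/t,y)$.

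On $W$-invariant functions the associated Dirichlet form is $\frac12\int|\nabla f|^2\delta_0\,dx$. A compactly supported Lipschitz function on $C$ extends to an invariant one on $\fa$, and radial mollification approximates it in the form norm by smooth invariant functions. Therefore the closure of $\frac12\int_C|\nabla f|^2\delta_0\,dx$ on such Lipschitz functions has the heat kernel
\be
q_t(x,y)=\mathrm{const}\cdot t^{-r/2-|k|}\,e^{-(|x|^2+|y|^2)/2t}\sum_{w\in W}E(x/t,wy),\qquad x,y\in C.
\label{q}
\ee

To estimate the sum, fix $x,y\in C$ and consider the positive functions
\be
f_w(s):=e^{-s\langle x,y\rangle}E(sx,wy),\qquad f_w(0)=1 .
\ee
We evaluate the equation for $E(\cdot,wy)$ at the point $sx$ with $\xi=sx$. Since $\{\sigma_\alpha w\}$ and $\{w\sigma_\alpha\}$ are the same set with the same weights, this gives
\be
sf_w'=-sV(w)f_w-\sum_{\alpha\in R_+}k_\alpha\,(f_w-f_{w\sigma_\alpha}).
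\label{ode}
\ee
Systems of this kind were used in \cite{RdJ,AT}. The idea is that at scale $s$ the solution is concentrated on $\Omega(s)$, from which it leaks at the rate $\kappa(s)/s$ given by Lemma \ref{L:out}. We therefore compare it with
\be
F:=\exp\Bigl(-\int_0^1\kappa(s)\frac{ds}{s}\Bigr)=\prod_{\alpha\in R_+}\max\{1,\mu(\sigma_\alpha)\}^{-k_\alpha}\asymp\prod_{\alpha\in R_+}\bigl(1+\alpha(x)\alpha(y)\bigr)^{-k_\alpha}.
\label{F}
\ee
The last step uses (\ref{Vmu}) and $V(\sigma_\alpha)=2\alpha(x)\alpha(y)$. We may assume $|k|>0$, since otherwise $E(x,y)=e^{\langle x,y\rangle}$.

For the lower bound, put $g(s):=\min_{w\in\Omega(s)}f_w(s)$. The set $\Omega(s)$ changes only at finitely many values of $s$, where it shrinks, so $g$ can only jump upwards. Between these values $g$ is Lipschitz, and for almost every $s$ we have $g'=f_w'$ with a minimizing $w\in\Omega(s)$. For this $w$, the terms $f_w-f_{w\sigma_\alpha}$ in (\ref{ode}) are at most $0$ if $w\sigma_\alpha\in\Omega(s)$, and at most $f_w$ otherwise. Lemma \ref{L:out} yields
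\be
g'\ge-\Bigl(\frac{\kappa(s)}{s}+\sum_{w\in\Omega(s)}V(w)\Bigr)g .
\ee
An element with $\mu(w)=0$ has $V(w)=0$, and any other element leaves $\Omega(s)$ at $s=1/\mu(w)$. By (\ref{Vmu}), the integral of the sum over $s>0$ is thus at most $c_+|W|$. As $e\in\Omega(1)$, we obtain
\be
f_e(1)\ge g(1)\ge e^{-c_+|W|}F .
\label{low}
\ee

For the upper bound we use $\|f\|^2=\sum_wf_w^2$. Equation (\ref{ode}) gives
\be
\frac s2\frac{d}{ds}\|f\|^2=-Q,\qquad Q:=s\sum_wV(w)f_w^2+\frac12\sum_{w,\alpha}k_\alpha(f_w-f_{w\sigma_\alpha})^2 .
\ee
Suppose that $\Omega(s)\ne W$, and set $b(s):=\min_{w\notin\Omega(s)}sV(w)>0$ and $\eta:=2|k|/b$. In the first sum of $Q$ we keep the terms with $w\notin\Omega(s)$. In the second we keep the pairs that join $\Omega(s)$ to its complement, each of which occurs twice. For such a pair, with $w\in\Omega(s)$, we use
\be
(f_w-f_{w\sigma_\alpha})^2\ge(1-\eta)f_w^2-\eta^{-1}f_{w\sigma_\alpha}^2 .
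\ee
By Lemma \ref{L:out},
\be
Q\ge\kappa(1-\eta)\sum_{w\in\Omega(s)}f_w^2+\frac b2\sum_{w\notin\Omega(s)}f_w^2\ \ge\ \Bigl(\kappa-\frac{2|k|^2}{b}\Bigr)\|f\|^2 .
\label{Q}
\ee
The second inequality holds because $\kappa\le|k|$ and $b/2+2|k|^2/b\ge2|k|$. If $\Omega(s)=W$, then $\kappa=0$, and $Q\ge(\kappa-2|k|^2/b)\|f\|^2$ remains true with $b=\infty$. The error term is integrable, since by (\ref{Vmu})
\be
\int_0^\infty\frac{ds}{s\,b(s)}\le\sum_{w:\ \mu(w)>0}\int_{1/\mu(w)}^\infty\frac{ds}{s^2V(w)}\le\frac{|W|}{c_-}.
\ee
Integration over $0<s\le1$ now gives
\be
\|f(1)\|\le|W|^{1/2}\,e^{2|k|^2|W|/c_-}\,F .
\label{up}
\ee
Together, (\ref{q}), (\ref{F}), (\ref{low}) and (\ref{up}) prove the conjecture of Graczyk and Sawyer.

\begin{proposition}\label{P:rat}
For every finite reflection group and all $k_\alpha\ge0$, uniformly in $x,y\in C$,
\be
E(x,y)\asymp\sum_{w\in W}E(x,wy)\asymp e^{\langle x,y\rangle}\prod_{\alpha\in R_+}\bigl(1+\alpha(x)\alpha(y)\bigr)^{-k_\alpha}.
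\ee
Consequently, uniformly in $x,y\in C$ and $t>0$,
\be
q_t(x,y)\asymp t^{-r/2}\,e^{-|x-y|^2/2t}\prod_{\alpha\in R_+}\bigl(t+\alpha(x)\alpha(y)\bigr)^{-k_\alpha}.
\label{qsharp}
\ee
\end{proposition}

\section{Trigonometric systems from $N$-fold products}

\subsection{The estimate for an arbitrary affine Weyl group}

Let $\widetilde W$ be an affine Weyl group acting on $\fa$, with a compact closed alcove $A$ of diameter $\ell$. Attach numbers $k_H\ge0$ to its reflecting hyperplanes $H$ in a $\widetilde W$-invariant way, and write $d_H$ for the distance to $H$. We consider any $\widetilde W$-invariant weight $\delta$ that has, near each point $p\in\fa$, the form
\be
\delta=\psi_p^2\prod_{H\ni p}d_H^{2k_H}\qquad\text{with $\psi_p$ smooth and positive.}
\label{weight}
\ee
The weights of the Sutherland systems, displayed in (\ref{sin}) below, are of this kind. Let $\cH$ be the finite set of reflecting hyperplanes that meet $A$. On $A$, each $d_H$ is a non-negative affine function and $\delta\asymp\prod_{H\in\cH}d_H^{2k_H}$.

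Our object is the heat kernel $p_t(x,y)$, with respect to $\delta\,dy$, of the Dirichlet form
\be
\cE(f)=\frac12\int_A|\nabla f|^2\,\delta\,dx ,
\label{form}
\ee
defined by closure from the Lipschitz functions on $A$. The general Gaussian bounds, recalled in the appendix, show that $p_t$ is continuous, that $p_t\asymp1$ for $t\ge t_0$ and any fixed $t_0>0$, and that
\be
p_t(x,y)\le C_0\,t^{-\nu}e^{-c_0|x-y|^2/t},\qquad 0<t\le1,
\label{crude}
\ee
with positive constants $C_0,c_0,\nu$. We wish to compare $p_t$ with
\be
\Phi_t(x,y):=t^{-r/2}\,e^{-|x-y|^2/2t}\prod_{H\in\cH}\bigl(t+d_H(x)d_H(y)\bigr)^{-k_H}.
\ee
Note that
\be
\Phi_t(x,y)\ge\mathrm{const}\cdot e^{-|x-y|^2/2t},\qquad 0<t\le1 .
\label{Philow}
\ee
For nearby points the comparison follows from Proposition \ref{P:rat}, as shown in the appendix.

\begin{lemma}\label{L:short}
There is $\rho>0$ such that $p_t(x,y)\asymp\Phi_t(x,y)$ for $0<t\le1$ and all $x,y\in A$ with $|x-y|\le\rho$.
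\end{lemma}

To reach distant points, we fix an integer
\be
N\ge\max\{2,\ 2\ell/\rho,\ \ell^2/(c_0\rho^2)\}
\label{N}
\ee
and split the time interval into $N$ equal parts. From now on constants may depend on $N$. With $z_0=x$ and $z_N=y$,
\be
p_t(x,y)=\int_{A^{N-1}}\prod_{j=1}^Np_{t/N}(z_{j-1},z_j)\prod_{j=1}^{N-1}\delta(z_j)\,dz_j .
\label{CK}
\ee

Call a step long if $|z_j-z_{j-1}|>\rho$. By (\ref{crude}) and (\ref{N}), the factor of a long step is at most
\be
\mathrm{const}\cdot e^{-c_0\rho^2N/2t}\le\mathrm{const}\cdot e^{-\ell^2/2t}.
\ee
The remaining factors integrate to at most $1$, since $p_t$ is symmetric and Markovian. In view of (\ref{Philow}), the chains with a long step contribute at most a constant times $\Phi_t(x,y)$ to (\ref{CK}). On all other chains, Lemma \ref{L:short} lets us replace $p_{t/N}$ by $\Phi_{t/N}$.

The increments $z_j-z_{j-1}$ have the fixed sum $y-x$, which plays the role of the monodromy. We obtain them from $N$ equal increments by a gauge transformation, writing
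\be
z_j=\bar z_j+\sqrt t\,\zeta_j,\qquad \bar z_j:=x+\frac jN(y-x),\qquad \zeta_0=\zeta_N=0 .
\ee
The equal increments are orthogonal to the gauge directions, and so
\be
\frac N{2t}\sum_{j=1}^N|z_j-z_{j-1}|^2=\frac{|x-y|^2}{2t}+\frac N2\sum_{j=1}^N|\zeta_j-\zeta_{j-1}|^2 .
\ee
This is the abelian case of the orthogonal decomposition in \cite[Section 2]{FP}, with all $\lambda_j=N$. It follows that
\be
\prod_{j=1}^N\Phi_{t/N}(z_{j-1},z_j)\prod_{j=1}^{N-1}\delta(z_j)\,dz_j\ \asymp\ \Phi_t(x,y)\,e^{-\frac N2\sum_j|\zeta_j-\zeta_{j-1}|^2}\prod_{H\in\cH}G_H^{k_H}\prod_{j=1}^{N-1}d\zeta_j ,
\label{integrand}
\ee
where, with the abbreviations $d_j=d_H(z_j)$, $a=d_H(x)$ and $b=d_H(y)$,
\be
G_H:=(t+ab)\,\frac{\prod_{j=1}^{N-1}d_j^2}{\prod_{j=1}^N(t+d_{j-1}d_j)} .
\ee

Each wall can now be treated separately. Put $D:=a+b+\sqrt t$ and $|\zeta|:=\max_j|\zeta_j|$. For $0<j<N$ we have
\be
\frac{a+b}N\le d_H(\bar z_j)\le a+b,\qquad |d_j-d_H(\bar z_j)|\le\sqrt t\,|\zeta| .
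\label{dj}
\ee
The key observation is that
\be
d_j\asymp D\ \text{ for all } 0<j<N\quad\Longrightarrow\quad G_H\asymp\frac{(t+ab)D^2}{(t+aD)(t+bD)}\asymp1 .
\label{key}
\ee
Indeed, each of the $N-2$ inner factors in the denominator of $G_H$ is then comparable to $D^2$. Moreover,
\be
(t+aD)(t+bD)=abD^2+t\bigl(t+(a+b)D\bigr)\asymp(ab+t)D^2 .
\ee

For the upper bound we distinguish two cases. If $a+b\ge2N\sqrt t\,(1+|\zeta|)$, then (\ref{dj}) shows that (\ref{key}) applies. Otherwise $a$, $b$ and all $d_j$ are at most $(2N+1)\sqrt t\,(1+|\zeta|)$, while the denominator of $G_H$ is at least $t^N$. In both cases
\be
G_H\le\mathrm{const}\cdot(1+|\zeta|)^{2N}.
\ee
The quadratic form in (\ref{integrand}) is positive definite, because $\zeta_0=0$. Hence the integral of (\ref{integrand}) is at most a constant times $\Phi_t(x,y)$.

For the lower bound we may assume $\sqrt t\le\min\{1/2,\rho/(4\ell)\}$, since $p_t\asymp1\asymp\Phi_t$ for the remaining $t\le1$. Fix a closed ball $B_0$ in the interior of $A$, and restrict (\ref{CK}) to the points
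\be
z_j=(1-\sqrt t)\,\bar z_j+\sqrt t\,v_j,\qquad v_j\in B_0,\quad 0<j<N .
\ee
They lie in $A$ by convexity. The variables $\zeta_j=v_j-\bar z_j$ satisfy $|\zeta_j|\le\ell$ and range over balls of a fixed radius. No step is long, since $|z_j-z_{j-1}|\le\ell/N+2\ell\sqrt t\le\rho$. Finally, $d_H$ is affine on $A$ and comparable to $1$ on $B_0$, so $d_j\asymp D$ and (\ref{key}) applies to every $H$. This part of the integral is therefore at least a constant times $\Phi_t(x,y)$. We have proved the following result.

\begin{theorem}\label{T:trig}
For every affine Weyl group, all multiplicities $k_H\ge0$ and every weight of the form (\ref{weight}),
\be
p_t(x,y)\asymp t^{-r/2}\,e^{-|x-y|^2/2t}\prod_{H\in\cH}\bigl(t+d_H(x)d_H(y)\bigr)^{-k_H}
\ee
uniformly in $x,y\in A$ and $0<t\le1$. For $t\ge1$ one has $p_t(x,y)\asymp1$.
\end{theorem}

\subsection{The examples given by symmetric spaces and twisted conjugations}

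Let $\Sigma$ be a crystallographic root system spanning $\fa^*$, possibly non-reduced, with Weyl group invariant multiplicities $m_\alpha\ge0$. The roots are no longer normalized to unit length. Let $\widetilde W$ be generated by the reflections in the hyperplanes $\alpha(x)=j\pi$, $j\in\mathbb Z$. The alcove and the Sutherland weight are
\be
A=\{x: 0\le\alpha(x)\le\pi\ \text{for all }\alpha\in\Sigma_+\},\qquad \delta(x)=\prod_{\alpha\in\Sigma_+}|\sin\alpha(x)|^{m_\alpha}.
\label{sin}
\ee
This weight has the form (\ref{weight}), where $2k_H$ is the sum of the $m_\alpha$ for which $\sin\alpha$ vanishes on $H$. Only the hyperplanes with $j=0$ or $j=1$ can meet $A$, and including one that misses $A$ changes $\Phi_t$ by a factor comparable to $1$. Theorem \ref{T:trig} thus reads
\be
p_t(x,y)\asymp\frac{t^{-r/2}\,e^{-|x-y|^2/2t}}{\prod_{\alpha\in\Sigma_+}\bigl[\bigl(t+\alpha(x)\alpha(y)\bigr)\bigl(t+(\pi-\alpha(x))(\pi-\alpha(y))\bigr)\bigr]^{m_\alpha/2}} .
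\label{suth}
\ee

Now let $X=U/K$ be a simply connected compact symmetric space with base point $o$, where $U$ and $K$ are connected. Take for $\fa\subset T_oX$ the tangent space of a maximal flat, and for $\Sigma$ the restricted roots with their multiplicities. They are normalized so that the numbers $\alpha(x)^2$ are the eigenvalues of the Jacobi operator of $x\in\fa$ on $\fa^\perp$. Then $n=\dim X=r+\sum_{\alpha\in\Sigma_+}m_\alpha$. We need the following classical facts, for which see \cite[Chapter VII]{Hel1} and \cite[Chapter I, \S5]{Hel2}. The flat meets the $K$-orbits orthogonally. The map $\Exp$ identifies $A$ isometrically with the orbit space $K\backslash X$. The Riemannian volume projects to a constant multiple of $\delta\,dx$.

Consequently the $K$-invariant Lipschitz functions on $X$ correspond to the Lipschitz functions on $A$, with the same length of the gradient. By averaging over $K$, they are dense in the invariant part of the Sobolev space $H^1(X)$. The invariant part of the Dirichlet form of $X$ is therefore (\ref{form}), and
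\be
\int_Kh_t(g\Exp y,\Exp x)\,dg=\mathrm{const}\cdot p_t(y,x).
\ee
By continuity this holds at all points. Setting $y=0$ in (\ref{suth}), we reach our main goal.

\begin{theorem}\label{T:sym}
On every simply connected compact symmetric space, the bound
\be
h_t(o,\Exp x)\asymp t^{-n/2}\,e^{-|x|^2/2t}\prod_{\alpha\in\Sigma_+}\bigl(t+\pi-\alpha(x)\bigr)^{-m_\alpha/2}
\ee
holds uniformly in $x\in A$ and $0<t\le1$, and $h_t\asymp1$ for $t\ge1$. Every pair of points is mapped by an isometry to a pair $(o,\Exp x)$ with $x\in A$, where $|x|$ is their distance.
\end{theorem}

We add three comments. First, in rank one we recover (\ref{sphere}) and the corresponding bounds of \cite{NSS2}. The case of a reduced root system with all $m_\alpha=2$ covers the simply connected compact Lie groups.

Second, the universal cover of an arbitrary compact symmetric space is the product of a Euclidean space and a space as in Theorem \ref{T:sym}. The heat kernel of the quotient is the sum of the product kernel over the deck transformations. All terms are positive, so inserting (\ref{main}) in each of them gives a sharp bound for $0<t\le1$ in this case too.

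Third, consider the twisted conjugation action of \cite{FP} on $G^N$, where $G$ is compact, simple and simply connected, and the scale factors of the metric satisfy $\sum_j1/\lambda_j=1$. By \cite[Lemma 1]{FP}, the invariant functions are the pull-backs of the twisted class functions on $G$ under the monodromy map. This map intertwines the Laplacians and the normalized Haar measures. The twisted Weyl integration formula \cite{We} gives a weight (\ref{sin}) on the twisted alcove, with all $m_\alpha=2$. Hence (\ref{suth}) also bounds the gauge averaged heat kernel of $G^N$, taken with respect to normalized Haar measure. The constants are independent of $N$ and of the $\lambda_j$.

\section{Conclusion}

We obtained sharp heat kernel bounds for all compact symmetric spaces and for the rational and trigonometric Calogero--Sutherland systems with non-negative multiplicities. In each case the Euclidean Gaussian is corrected by one factor for each nearby reflecting hyperplane. That these factors simply multiply, although the walls are not orthogonal, is due to Lemma \ref{L:deg}.

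Some questions remain. Our constants depend on the order of the Weyl group, so we learn nothing about the limit of large rank. The proof of Proposition \ref{P:rat} uses the sign of the $k_\alpha$, and negative multiplicities are not covered. Positivity is also essential in (\ref{CK}). For this reason the matrix-valued heat kernels of the systems in \cite{FP} with non-trivial spin would need a further idea.

\appendix
\section{Appendix on localization}

We first justify the general bounds quoted in Section 4. The form (\ref{form}) is regular and strongly local. Since $A$ is convex, its intrinsic metric is a constant multiple of the Euclidean one. For $0<\varrho\le\ell$, the volume of a ball satisfies
\be
\mathrm{vol}(x,\varrho):=\int_{A\cap B(x,\varrho)}\delta\,dy\asymp\varrho^r\prod_{H\in\cH}\bigl(\varrho+d_H(x)\bigr)^{2k_H}.
\ee
The upper bound is immediate. For the lower bound, integrate over $(1-\epsilon)x+\epsilon B_0$ with $\epsilon=\varrho/(2\ell)$ and $B_0$ as in Section 4. In particular, the measure is doubling.

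A log-concave weight on a convex set of diameter $d$ satisfies the Poincar\'e inequality with constant $d^2/\pi^2$ \cite{FNT}. As $\delta$ is comparable to the log-concave function $\prod_{H\in\cH}d_H^{2k_H}$, the Poincar\'e inequality holds on all sets $A\cap B(x,\varrho)$ with a constant of order $\varrho^2$. By Sturm's theorem \cite{St}, these two properties imply that $p_t$ is continuous and is bounded above and below, for all $t>0$, by expressions
\be
\mathrm{const}\cdot\mathrm{vol}(x,\sqrt t)^{-1}\exp\bigl(-\mathrm{const}\cdot|x-y|^2/t\bigr).
\ee
This gives (\ref{crude}), and $p_t\asymp1$ for $t\ge t_0$.

\begin{proof}[Proof of Lemma \ref{L:short}]
Fix $p\in A$. Choose a ball $B=B(p,R)$ whose closure meets only the reflecting hyperplanes through $p$ and lies in a neighbourhood where (\ref{weight}) holds. The reflections in these hyperplanes generate a finite group $W$, with $p$ as origin, and $A\cap B=C\cap B$ for a chamber $C$. Let $\delta_0$ and $q_t$ be the weight and the kernel of Section 3 for this group, and write $\psi=\psi_p$. Thus $\delta=\psi^2\delta_0$ on $B$, and $\psi$ is $W$-invariant. The remaining hyperplanes stay away from $B$, so (\ref{qsharp}) gives
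\be
q_t(x,y)\asymp\Phi_t(x,y),\qquad x,y\in A\cap B,\quad 0<t\le1 .
\label{A1}
\ee

Let $u$ be Lipschitz with compact support in $A\cap B$. Extending $u$ invariantly and integrating by parts, we find
\be
\frac12\int_{A\cap B}|\nabla(u/\psi)|^2\delta\,dx=\int_{A\cap B}\Bigl(\frac12|\nabla u|^2+Pu^2\Bigr)\delta_0\,dx,\qquad
P=\frac1\psi\Bigl(\frac12\Delta\psi+\sum_{\alpha\in R_+}k_\alpha\frac{\partial_\alpha\psi}{\alpha(x)}\Bigr).
\ee
The function $P$ is bounded, because $\psi$ is smooth and even under each reflection. Denote by $p_t^B$ and $q_t^B$ the kernels of the two diffusions killed on leaving $B$. The last identity shows that $\psi(x)\psi(y)p_t^B(x,y)$ is the kernel obtained from $q_t^B$ by adding the bounded potential $P$. The Feynman--Kac formula then gives
\be
p_t^B\asymp q_t^B\quad\text{almost everywhere, for } 0<t\le1 .
\label{A2}
\ee

Both diffusions have continuous paths, so they leave $B$ through its boundary sphere. By the strong Markov property at the exit time and by (\ref{crude}), for almost all $x,y\in A\cap B(p,R/2)$ and $t\le1$,
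\be
0\le p_t(x,y)-p_t^B(x,y)\le\sup_{s\le t,\ z\in A\cap\partial B}p_s(z,y)\le\mathrm{const}\cdot e^{-c_1/t}
\label{A3}
\ee
with some $c_1>0$. By (\ref{qsharp}) the same estimate holds for $q_t-q_t^B$, after decreasing $c_1$ if necessary.

Choose $0<\epsilon<R/2$ with $2\epsilon^2<c_1$. For $x,y\in A\cap B(p,\epsilon)$, inequality (\ref{Philow}) gives $\Phi_t\ge\mathrm{const}\cdot e^{-2\epsilon^2/t}$. Hence the errors in (\ref{A3}) are $o(\Phi_t)$ as $t\to0$, uniformly in such $x,y$. Combining this with (\ref{A1}) and (\ref{A2}), we obtain $p_t\asymp\Phi_t$ there for all sufficiently small $t$, first almost everywhere and then everywhere by continuity. For the remaining $t\le1$ both sides are comparable to $1$.

Finally, cover $A$ by finitely many of the balls $B(p,\epsilon)$, and take $\rho$ smaller than a Lebesgue number of this cover.
\end{proof}

\end{document}
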